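\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\title[A maximal estimate on $\T$]{A sharp $L^{9/2}$ maximal estimate for the Schr\"odinger equation on $\T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the periodic Schr\"odinger maximal operator at frequency $N$ maps $L^2(\T)$ to $L^{9/2}(\T)$ with norm $O(N^{5/18+\eps})$, which is sharp up to the endpoint. Consequently, solutions on the circle converge almost everywhere to initial data in $H^s(\T)$ for $s>5/18$. The previous exponent was $5/16$, and the conjectured one is $1/4$. We also bound the Hausdorff dimension of divergence sets and of large value sets of weighted Weyl sums.
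\end{abstract}

\maketitle

\noindent{\small{\bf Key Words:} Periodic Schr\"odinger equation; Maximal estimate; Pointwise convergence; Large sieve; Hausdorff dimension.\\
{\bf AMS Classification:} 42B25, 35Q41, 11L15.}

\section{Introduction}

The subject of this paper is the inequality
\begin{equation}\label{max}
\Big\|\sup_{0<t<1}|u(x,t)|\Big\|_{L^p(\T)}\le C N^{s}\Big(\sum_{n=1}^N|a_n|^2\Big)^{1/2}
\end{equation}
for arbitrary complex coefficients $a_n$, where
\[
u(x,t)=\sum_{n=1}^N a_n e^{2\pi i(nx+n^2t)}.
\]
After a linear change of time, $u$ is a solution $e^{it\Delta}f$ of the Schr\"odinger equation on the circle.

Such inequalities govern Carleson's problem, which asks for which $s$ one has $e^{it\Delta}f\to f$ almost everywhere for all $f\in H^s$. On $\R$ the answer is $s\ge\frac14$, by Carleson \cite{Car} and Dahlberg and Kenig \cite{DK}. On $\R^d$ the threshold is $\frac d{2(d+1)}$, by Bourgain \cite{B16}, Du, Guth and Li \cite{DGL}, and Du and Zhang \cite{DZ}.

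On $\T^d$, the Strichartz estimates of \cite{B93,BD} show that $s>\frac d{d+2}$ suffices; see Moyua and Vega \cite{MV} and Compaan, Luc\`a and Staffilani \cite{CLS}. For constant coefficients, the Euclidean exponent was obtained by Barron \cite{Bar} and Baker \cite{Bak} when $d=1$, and by Miao, Yuan and Zhao \cite{MYZ} when $d\ge2$. The last paper proposes the same exponent for arbitrary coefficients. For $d\ge2$ this was disproved by Cen, Gao and Zhang \cite{CGZ} and by Fenves and Tan \cite{FT}, who showed that $\frac d{d+2}$ is the threshold.

The circle is therefore the only standard torus on which the threshold is unknown. It is conjectured that \eqref{max} holds with $p=4$ and $s>\frac14$. A proof must use the arithmetic of the squares, since the analogue for general convex sequences fails \cite{FRW}. Demeter \cite{D1,D2} studied the level sets through a $TT^*$ argument and a count of joint neighbours in the resulting graph. In \cite{D2} he proved the conjectured level set bound at heights above $N^{9/28}$, and he obtained \eqref{max} for $p=\frac{16}3$ and $s>\frac5{16}$.

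Our main result is the following.

\begin{thm}\label{main}
The estimate \eqref{max} holds for $s>\frac5{18}$ when $1\le p\le\frac92$, and for $s>\frac12-\frac1p$ when $p\ge\frac92$.
\end{thm}

We work with the density $F=|u|^2$, whose $m$th spatial Fourier coefficient depends only on $mt$ modulo one. If the maps $t\mapsto mt$ kept apart the times at which $u$ is large, the large sieve would give the conjecture. The task is to control the pairs of times which these maps identify.

Since $F\ge0$, its average over a coset of the subgroup of $\T$ of a large prime order is still large. This is van der Corput's inequality along a progression, and it lets us keep only frequencies $m$ with a prime factor above $N^{1/2}$. Two times identified by such an $m$ differ, up to a small error, by a fraction whose denominator is either small or divisible by that prime. We treat small denominators by counting paths, after a stopping rule has removed their common factors. For the others, a sum--product type estimate shows that too many identifications force many large values into cosets of finite subgroups of $\T^2$. By Bessel's inequality, these cosets then carry more mass than the large sieve allows. Decoupling is not used.

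\begin{remark}
For $p\ge\frac92$ the theorem is sharp up to the endpoint, as one sees from $a_n=1$, $|x|\le\frac1{100N}$ and $t\to0$. We do not reach the full conjecture, and the range $\frac14<s\le\frac5{18}$ is left open.
\end{remark}

\subsection{Applications: pointwise convergence and large values}

We define $e^{it\Delta}f(x)$ as the limit of the dyadic partial sums of its Fourier series.

\begin{thm}\label{conv}
Let $f\in H^s(\T)$ with $\frac5{18}<s\le\frac12$. Then $e^{it\Delta}f(x)\to f(x)$ as $t\to0$ for almost every $x$. The exceptional set has Hausdorff dimension at most $\frac92(\frac12-s)$.
\end{thm}

Eceizabarrena and Luc\`a \cite{EL} showed that the supremum of these dimensions is at least $2-4s$. The level set estimates of \cite{D2} give the upper bound $\max(2-4s,11-32s)$, which Theorem \ref{conv} improves for $s<\frac7{22}$.

\begin{prop}\label{weyl}
Let $|a_n|\le1$ and $\frac79<\alpha\le1$. The set of $x$ such that $\sup_t|\sum_{n\le N}a_ne^{2\pi i(nx+n^2t)}|\ge N^\alpha$ for infinitely many $N$ has Hausdorff dimension at most $\frac92(1-\alpha)$.
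\end{prop}

\subsection{Notation}

We write $e(x)=e^{2\pi ix}$ and $\|x\|=\operatorname{dist}(x,\Z)$. From now on $p$ denotes a prime. Fix a small $\eta>0$, let $N$ be large, and let $Z\asymp N^\eta$ be a power of two. Constants in $O(\cdot)$, $\ll$ and $\asymp$ may depend on $\eta$. We write $X\lesssim X'$ if $X\ll_\eps N^\eps X'$ for all $\eps>0$, and $X\lessapprox X'$ if $X\lesssim Z^CX'$ with $C$ absolute. The relation $x\sim X$ means $X\le x<2X$. We often use the fact that a nonzero integer of size $N^{O(1)}$ has $\lesssim1$ divisors.

Let $g\le U$ be a positive integer. Cut $\T$ into $\lceil U/g\rceil$ equal arcs. Their preimages under $x\mapsto gx$ are the \emph{$g$-cells at scale $U$}. The points of one $g$-cell have the form $x_0+j/g+O(1/U)$, and we call $j\in\Z/g\Z$ the \emph{label}. The $gf$-cells at scale $U$ are the preimages under $x\mapsto gx$ of the $f$-cells at scale $U/g$. A $g$-cell meets $O(1)$ consecutive $gf$-cells. When the two partitions need to be nested, we assign each $g$-cell to the $gf$-cell determined by the midpoint of its arc. This changes sums of squares of masses by bounded factors only.

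Section 2 reduces Theorem \ref{main} to two propositions, which are proved in Sections 3 and 4. Section 5 contains the applications.

\section{Proof of Theorem \ref{main}}

Normalize $\sum|a_n|^2=1$ and put $F=|u|^2$. We shall prove the following level set estimate.

\begin{prop}\label{level}
Let $E\subset\T^2$ consist of $K^9$ points $z=(x,t)$ whose first coordinates are $1/N$-separated. Then $\min_EF\lesssim N/K^4$.
\end{prop}

Put $P=N/K^4$, and let $\cP$ be the set of primes in $(P/2,P]$. Since $K^9\le N$, we have $P\ge K^5$ and $P\ge N^{5/9}$. Until the end of Section 4 we assume that
\begin{equation}\label{hyp}
F\ge Z^BP\quad\text{on }E,
\end{equation}
where $B$ is a sufficiently large absolute constant, and we seek a contradiction. This suffices because $\eta$ is arbitrary. The exponents implicit in $\lessapprox$ will not depend on $B$. Since $F\le N$, we have $K^4\ge Z^B$.

\subsection{Preliminaries}

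We use the large sieve in the following form. For a complex measure $c$ on $\T$ and $H\ge1$,
\begin{equation}\label{LS}
\sum_{|m|\le2H}|\widehat c(m)|^2\ll H\sum_I|c|(I)^2,
\end{equation}
where $I$ runs over the $1$-cells at scale $H$. We also use its dual. Write
\[
F(x,t)=\sum_{|m|<N}F_m(t)e(mx),\qquad F_m(t)=\sum_{2\le v\le2N}c_{m,v}e(mvt),
\]
where $c_{n-n',n+n'}=a_n\overline{a_{n'}}$ and $F_0=1$. If every arc of length $1/N$ contains at most $A$ of the numbers $mt_i$, then
\begin{equation}\label{LSF}
\sum_i|F_m(t_i)|^2\ll AN\sum_v|c_{m,v}|^2.
\end{equation}
Let $\cE_\nu=\sum_{m\ne0,\ \nu\mid m}\sum_v|c_{m,v}|^2$. Then $\cE_1\le1$ and $\sum_\nu\cE_\nu\lesssim1$.

Let $\chi(y)=(1-|y|)_+\exp(-|y|)$. Its Fourier transform is the convolution of a Fej\'er kernel and a Poisson kernel, so $\widehat\chi(y)\asymp(1+y^2)^{-1}$. Hence
\[
k_R(y):=\sum_r\chi(r/R)e(ry)\asymp R(1+R\|y\|)^{-2}\quad(R\ge1),
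\]
while $k_R=1$ for $R\le1$. If $\psi$ is Lipschitz and supported in $[-1,1]$, and $\psi'$ has bounded variation, Poisson summation gives
\begin{equation}\label{dom}
\Big|\sum_r\psi(r/R)e(ry)\Big|\ll\operatorname{Var}(\psi')\,k_{R/2}(y).
\end{equation}

The next lemma combines \eqref{LS} with the divisor bound, as in \cite[Lemma 4.1]{D2}.

\begin{lemma}\label{cells}
Let $c$ be a positive measure of total mass $M$, and take cells at scale $U$. For a large absolute constant $C$,
\begin{gather}
\sum_{g\text{-cells }I}\big(c(I)-CMg/U\big)_+^2\ll\frac gU\sum_{0<|r|\le U/g}|\widehat c(gr)|^2,\label{one}\\
\sum_{g\le U}\frac1g\sum_{g\text{-cells }I}\big(c(I)-CMg/U\big)_+^2\lesssim\sum_{1\text{-cells }I}c(I)^2.\label{rich}
\end{gather}
If $O(U/G)$ of the $1$-cells have positive mass, then
\begin{equation}\label{all}
\sum_{g\le G}\frac1g\sum_{g\text{-cells }I}c(I)^2\lesssim\sum_{1\text{-cells }I}c(I)^2.
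\end{equation}
\end{lemma}

\begin{proof}
Let $R=U/g$. For $y$ in the arc defining $I$ we have $c(I)\ll R^{-1}\int k_R(gx-y)\,dc(x)$. Subtract the zero frequency, square, and integrate in $y$ to get \eqref{one}. The divisor bound and \eqref{LS} then give \eqref{rich}. The subtracted terms contribute $O(GM^2/U)$ to \eqref{all}, which is acceptable by Cauchy--Schwarz.
\end{proof}

\subsection{Good primes and a stopping rule}

Call $m\ne0$ \emph{sparse} for $t$ if at most $2ZK^4$ points of $E$ satisfy $\|m(t-t')\|\le1/N$. Call two times \emph{$p$-linked} if
\[
\|l(t-t')-j/p\|\le C_0/(NP)\quad\text{for some }1\le l\le2K^4\text{ and }p\nmid j,
\]
where $C_0$ is a large absolute constant. In that case there is a reduced fraction $a/q$ with $p\mid q$, $q\le2N$ and $|q(t-t')-a|\ll1/N$. A symmetric convex region of area $A$ contains $O(1+A)$ primitive lattice points. So two times are $p$-linked for $O(1)$ primes $p\in\cP$.

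We say that $p\in\cP$ is \emph{good} for $(x,t)\in E$ if
\begin{gather}
\text{at most $ZK^4$ points of $E$ have times $p$-linked to $t$},\label{G1}\\
\sum_{p\mid m,\ m\text{ sparse for }t}|F_m(t)|^2\le Z^2/K.\label{G2}
\end{gather}
On $E\times\cP$, the count in \eqref{G1} has average $\lesssim K^9/P\le K^4$. By \eqref{LSF}, the sum in \eqref{G2} has average $\lesssim ZNK^4/(K^9P)=Z/K$. Thus all but a proportion $o(1)$ of the pairs are good.

For an integer $\nu\ge1$ and a power of two $\Delta\ge1$, put $\varrho=\nu\Delta$ and
\[
\Pi_{p,\nu,\Delta}(z)=\sum_r\chi\Big(\frac{r\varrho}{K^4}\Big)F_{p\nu r}(t)e(p\nu rx)=\int F(x-y,t)k_{K^4/\varrho}(p\nu y)\,dy\ge0.
\]
Since $u$ has degree $N$ in $x$, we have $F(z)\ll\int F(x-y,t)k_N(y)\,dy$. Therefore $\Pi_{p,1,1}\gg F/P\ge Z^B$ on $E$.

Let $\cP(z,\nu,\Delta)$ be the set of primes that are good for some $z^*\in E$ with $\|\nu(t-t^*)\|\le\varrho/N^2$, and set
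\[
\Phi(z,\nu,\Delta)=\frac1{|\cP|}\sum_{p\in\cP(z,\nu,\Delta)}\Pi_{p,\nu,\Delta}(z).
\]
At least half of the points of $E$ have $\Phi(z,1,1)\gg Z^B$. For each of them, choose $(\nu,\Delta)$ with $\varrho\le K^4$ maximizing $\varrho^\eta\Phi(z,\nu,\Delta)$. Since $\Phi\le1$ when $\varrho>K^4$, this choice satisfies
\begin{equation}\label{stop}
\Phi(z,\nu,\Delta)\gg Z^{B-1},\qquad \Phi(z,\nu',\Delta')\le Z^{-\eta}\Phi(z,\nu,\Delta)\ \text{ if }\nu'\Delta'\ge Z\varrho.
\end{equation}
Some pair $(\nu,\Delta)$ is chosen by a nonempty set $E'$ of $\gtrsim K^9\cE_\nu$ points. Fix this pair and put
\[
(\xi,\theta)=(\nu x,\nu t),\qquad U=N/\varrho,\qquad V=NU,\qquad G_0=U/P=K^4/\varrho.
\]
We take cells in $\xi$ at scale $U$ and cells in $\theta$ at scale $V$. A \emph{$g$-class} is the set of points with $\theta$ in a given $g$-cell. A \emph{$g$-box} is the part of a $g$-class with $\xi$ in a given $g$-cell. A \emph{slice} is a $1$-class.

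Each spatial $1$-cell contains $O(\varrho)$ points of $E$. Split $E'$ at random into $\varrho$ parts. By Chernoff's inequality, we may arrange that every part meets each of $N^{O(1)}$ prescribed sets $A$ in $\lesssim1+|A|/\varrho$ points. Take the largest part, keep one point in each occupied spatial $1$-cell, and pigeonhole the sizes of the slices. We obtain $Y\subset E'$ such that:
\begin{enumerate}
\item[(Y1)] $K^9\cE_\nu/\varrho\lesssim|Y|\lesssim K^9/\varrho$;
\item[(Y2)] $Y$ has at most one point in each spatial $1$-cell, so $|Y|\ll U$, and its nonempty slices have comparable sizes;
\item[(Y3)] $\#\{z\in Y:mt\in I\}\lesssim1+\varrho^{-1}\#\{z\in E:mt\in I\}$ for all arcs $I$ and $|m|\le N$.
\end{enumerate}
From now on classes, boxes and slices are subsets of $Y$. By \eqref{LSF}, (Y3) and (Y1),
\begin{equation}\label{energy}
\sum_{z\in Y}\ \sum_{\nu\mid m,\ m\text{ sparse for }t}|F_m(t)|^2\lessapprox\frac{K^4}\varrho N\cE_\nu\lesssim\frac{N|Y|}{K^5}.
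\end{equation}

Let $\mathfrak m_t$ be the image of the probability measure $F(x,t)\,dx$ under $x\mapsto\nu x$. Its Fourier coefficients are $F_{\nu m}(t)$.

\begin{lemma}\label{bessel}
Let $q\le U$.
\begin{enumerate}
\item[(a)] Each $q$-class contains at most $K^4$ nonempty $q$-boxes.
\item[(b)] Let $W\subset Y$ be nonempty, and suppose that $\|q(\theta-\nu t_0)\|\ll q/V$ and $\|q(\xi-\xi')\|\ll q/U$ for $z,z'\in W$. Let $f=f(z,z')$ be the reduced denominator of the multiple of $1/q$ nearest to $\theta-\theta'$, and put
\[
\Gamma(W)=\max_{z\in W}\sum_{z'\in W}f^{-1/2}\Big(1+\frac Uf\|f(\xi-\xi')\|\Big)^{-2}.
\]
Then some spatial $q$-cell $I$ within $O(Z)$ cells of $W$ satisfies
\[
\mathfrak m_{t_0}(I)\gtrapprox\frac{Z^B|W|}{K^4\,\Gamma(W)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta\in C_c^\infty(\R)$. Suppose that $\tau=a/q_1+O(\Delta/N^2)$ with $\gcd(a,q_1)=1$ and $q_1\Delta\le N$. Poisson summation, the bound $\sqrt{2q_1}$ for Gauss sums, and integration by parts give the standard major arc estimate (cf.\ \cite{B93})
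\begin{equation}\label{kernel}
\Big|\frac1N\sum_n\zeta(n/N)e(ny+n^2\tau)\Big|\ll_Aq_1^{-1/2}\Big(1+\frac N\Delta\operatorname{dist}(y,q_1^{-1}\Z)\Big)^{-A}.
\end{equation}
Take $\zeta$ real and equal to $1$ on $[0,1]$, and put
\[
\phi_z(y)=N^{-1/2}\sum_n\zeta(n/N)e\big(n(y-x)+n^2(t_0-t)\big).
\]
Then $|\langle u(\cdot,t_0),\phi_z\rangle|^2=F(z)/N\ge Z^B/K^4$. For $\tau=t-t'$ we have $f\mid q_1\mid\nu f$, so \eqref{kernel} gives
\[
|\langle\phi_z,\phi_{z'}\rangle|\ll f^{-1/2}\Big(1+\frac Uf\|f(\xi-\xi')\|\Big)^{-2}\le\Big(1+\frac Uq\|q(\xi-\xi')\|\Big)^{-2}.
\]
For (a), choose one point from each box of the class. Their Gram matrix has norm $O(1)$, so there are $O(K^4/Z^B)$ of them. For (b), the Gram matrix has norm $O(\Gamma(W))$. By \eqref{kernel}, each $\phi_z(y)$ is $O(N^{-10})$ unless $\nu y$ lies within $O(Z)$ cells of $W$. Apply Bessel's inequality to the restriction of $u(\cdot,t_0)$ to this set.
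\end{proof}

\subsection{Proof of Proposition \ref{level} and Theorem \ref{main}}

Given positive integers $n_z$ for $z\in Y$, say that $z$ \emph{admits} $g$ if $\gcd(g,n_z)\le Z$. It then admits every divisor of $g$. For a slice $\sigma$, let $\rho_g(\sigma)$ count the ordered pairs of points of $\sigma$, possibly equal, which admit $g$ and lie in the same spatial $g$-cell. Put
\[
S_g=\sum_{g\text{-classes }D}\Big(\sum_{\sigma\subset D}\rho_g(\sigma)^{1/2}\Big)^2.
\]

\begin{prop}\label{low}
There are integers $n_z\le N^{O(1)}$ such that $\sum_{g\le G_0}S_g/g\lessapprox K|Y|$.
\end{prop}

Fix these integers. Let $\chi_1$ be smooth, even, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Define
\[
w_z(r)=\chi(r/G_0)\big(1-\chi_1(Zr/G_0)\big)\mathbf 1_{\gcd(r,n_z)\le Z}.
\]
This weight is supported on $G_0/(2Z)\le|r|\le G_0$. By M\"obius inversion,
\begin{equation}\label{mob}
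\mathbf 1_{\gcd(r,n_z)\le Z}=1+\sum_{d\mid n_z,\ d>Z}\lambda_d\mathbf 1_{d\mid r},\qquad|\lambda_d|\lesssim1.
\end{equation}
Let $Y_p$ be the union of the slices containing a point $z$ with $p\in\cP(z,\nu,\Delta)$. For every $z\in Y_p$ there is thus $z^*\in E$ such that
\begin{equation}\label{star}
p\text{ is good for }z^*\quad\text{and}\quad\|\nu(t-t^*)\|\le2/V.
\end{equation}

Consider
\[
\Sigma=\sum_{p\in\cP}\sum_{z\in Y_p}\sum_rw_z(r)F_{p\nu r}(t)e(pr\xi).
\]
By \eqref{mob} and \eqref{dom}, the inner sum is $\Pi_{p,\nu,\Delta}(z)$ plus $\lesssim1$ errors. Each error is $\lesssim\Pi_{p,\nu d,\Delta'}(z)$ for a pair $(d,\Delta')$, independent of $p$, with $\Delta'\ge2\Delta$ and $d\Delta'\ge Z\Delta$. The set of $p$ with $z\in Y_p$ contains $\cP(z,\nu,\Delta)$, and by \eqref{star} it is contained in $\cP(z,\nu d,\Delta')$. Positivity and \eqref{stop} therefore give
\begin{equation}\label{lower}
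\Sigma\gtrsim Z^{B-1}P|Y|.
\end{equation}

For an upper bound, take a nonzero smooth even $\psi\ge0$ supported in $[-\frac1{20},\frac1{20}]$, and let $\varphi=\psi*\psi$. The map $(p,r)\mapsto pr$ is injective on our range, so Cauchy--Schwarz gives
\[
\Sigma^2\ll\cE_\nu\sum_{p,r}\sum_{v\in\Z}\widehat\varphi\Big(\frac{vp}{NP}\Big)\Big|\sum_{z\in Y_p}w_z(r)e\big(pr(\xi+v\theta)\big)\Big|^2.
\]
Poisson summation in $v$ yields $\Sigma^2\ll N\cE_\nu(\mathrm I+\mathrm{II})$, where
\begin{align*}
\mathrm I&=\sum_{p,r}NP\int_\T\Big|\sum_{z\in Y_p}w_z(r)e(pr\xi)\psi(NP\|r\theta-y\|)\Big|^2dy,\\
\mathrm{II}&=\sum_p\sum_{z,z'\in Y_p}\Big|\sum_r\sum_{j=1}^{p-1}w_z(r)w_{z'}(r)e\big(pr(\xi-\xi')\big)\varphi\big(NP\|r(\theta-\theta')-\tfrac jp\|\big)\Big|.
\end{align*}

In $\mathrm I$, fix $r$ and $y$, put $g=|r|$, and split the inner sum into slices. Only $O(Z)$ consecutive $g$-classes occur. Since $Y_p$ is a union of slices, the triangle inequality removes the condition $z\in Y_p$. By \eqref{LS}, the sum over one slice $\sigma$ has $\ell^2$ norm in $p$ at most $O((PZ\rho_g(\sigma))^{1/2})$. Minkowski's inequality and Proposition \ref{low} give
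\[
\mathrm I\lessapprox P\sum_{g\le G_0}S_g\lessapprox KU|Y|.
\]

\begin{prop}\label{top}
We have $\mathrm{II}\lessapprox KU|Y|$.
\end{prop}

Together with (Y1), these bounds give $\Sigma^2\lessapprox N\cE_\nu KU|Y|\lesssim P^2|Y|^2$. This contradicts \eqref{lower} and proves Proposition \ref{level}.

Now let $\lambda>0$. By Proposition \ref{level}, a maximal $1/N$-separated subset of $\{x:\sup_t|u|>\lambda\}$ has $\lesssim(N/\lambda^2)^{9/4}$ points. Let $\mu$ be a measure with $\mu(I)\le|I|^\beta$ for all arcs $I$, where $0<\beta\le1$. The level set has $\mu$-measure $\lesssim N^{9/4-\beta}\lambda^{-9/2}$. Integrating over $1\le\lambda\le N^{1/2}$, we find
\begin{equation}\label{fractal}
\Big\|\sup_t|u|\Big\|_{L^{9/2}(\mu)}\lesssim N^{\frac12-\frac{2\beta}9}.
\end{equation}
For Lebesgue measure this is Theorem \ref{main} in $L^{9/2}$. The other cases follow from H\"older's inequality and $|u|\le N^{1/2}$. \qed

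\section{Proof of Proposition \ref{low}}

\subsection{Two combinatorial lemmas}

Let $G\ge Z$, and let $g$ run over $(G/Z,G]$. Let $\Omega$ be a set of at most $N$ points of one of the following kinds.
\begin{enumerate}
\item[(A)] $\Omega\subset\T$ has at most one point in each $1$-cell at a scale $V_0\ge G$. A \emph{line of modulus $g$} is a $g$-cell.
\item[(B)] $\Omega\subset\T^2$ has at most one point in each spatial $1$-cell, at scales $(U_0,V_0)$ with $G^3\le U_0\le N$ and $V_0\ge U_0^2$. A line of modulus $g$ is a $g$-box, and labels refer to the time variable.
\end{enumerate}
An \emph{incidence set} is a set of pairs $(\omega,g)$. Relative to it, $\omega$ lies on a line of modulus $g$ only if $(\omega,g)$ belongs to the set. It has \emph{type} $(L,h)$ if each point lies on at most $L$ lines and each line carries at most $h$ points. It is \emph{degenerate} if on each line all labels $j$ satisfy $\gcd(j-j_0,g)>Z$ for some $j_0$. Sorting by this gcd shows that
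\begin{equation}\label{deg}
\begin{gathered}
\text{the points of a line of a degenerate set lie in $\lesssim1$ cells}\\
\text{(classes, in case (B)) of moduli $d\mid g$ with $d<G/Z$.}
\end{gathered}
\end{equation}

In a set of type $(L,h)$, call a line \emph{active} if, for every $j_0$, more than $h/Z$ of its points have $\gcd(j-j_0,g)\le Z$. For $L,h\ge1$, an \emph{$(L,h)$-system} is a nonempty subset of $\Omega$ with an incidence set of type $(L,h)$ having the following property: for every $n\le N^3$, each point lies on more than $L/Z$ active lines with $\gcd(g,n)\le Z$.

\begin{lemma}\label{peel}
There are integers $n_\omega\le N^{O(1)}$ such that the pairs with $\gcd(g,n_\omega)\le Z$ are covered by $O(1)$ incidence sets. Each of these is degenerate, or has a type $(L,h)=(GZ^{-i},NZ^{-i'})$ for which $\Omega$ contains an $(L,h)$-system.
\end{lemma}

\begin{proof}
Take a set of type $(L,h)$, and suppose that there is no $(L,h)$-system. We can then delete all points one at a time, so that each deleted point has an integer $n\le N^3$ for which it lies on at most $L/Z$ currently active lines with $\gcd(g,n)\le Z$. These incidences form a set of type $(L/Z,h)$. Discard the incidences with $\gcd(g,n)>Z$. When a line is first inactive, all but at most $h/Z$ of its remaining points have $\gcd(j-j_0,g)>Z$ for some $j_0$. So the other incidences split into a degenerate set and a set of type $(L,h/Z)$.

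Start with type $(G,N)$ and repeat. A set with $L<1$ or $h<1$ is empty, so the process ends after $O(1)$ steps. Let $n_\omega$ be the product of the integers attached to $\omega$.
\end{proof}

The next lemma is a version of the Moore bound for graphs without short cycles.

\begin{lemma}\label{paths}
Suppose that $\Omega$ contains an $(L,h)$-system. In case \textup{(A)},
\[
L^{j-i}h^j\lessapprox|\Omega|\big(1+G^{2j-i}/V_0\big)\qquad(0\le i\le2\le j\le6,\ G^j\le N^3).
\]
In case \textup{(B)}, $Lh\lessapprox G^{5/4}$.
\end{lemma}

\begin{proof}
Fix a point $\omega_0$ of the system. Consider paths of $j$ steps from $\omega_0$ in which step $l$ follows an active line of modulus $g_l$ and changes the label by $b_l$, with
\[
\gcd(b_l,g_l)\le Z,\qquad\gcd(g_l,g_1\cdots g_{l-1})\le Z.
\]
Each step offers at least $L/Z$ lines and $h/Z$ points on each. The displacement is $w+O(1/V_0)$, where $w=\sum b_l/g_l$. The summation map from $\prod\Z/g_l\Z$ to $\mathbb Q/\Z$ has kernel of size at most $Z^j$, and $(b_l)$ has order at least $g_1\cdots g_j/Z^{2j}$. So the denominator of $w$ is $g_1\cdots g_j/c$ with $c\le Z^{3j}$. Hence $w$ determines all $g_l$ and $b_l$ up to $\lesssim Z^{4j}$ choices.

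In case (A), these data determine the path up to $O(1)$ choices. Distinct values of $w$ differ by at least $G^{-2j}$, and counting endpoints proves the case $i=0$. If $g_1$ is fixed, they differ by at least $G^{1-2j}$, which proves the case $i=1$.

For $i=2$, fix $g_1$, make $j-1$ steps, and choose only the line for the last step. There are $\gtrapprox(Lh)^{j-1}$ ways to do so. Let $w$ be the sum over the first $j-1$ steps. The last line confines $g_jw$ to an arc of length $O(G/V_0)$, and distinct values of $g_jw$ differ by at least $G^{3-2j}$. Since $\gcd(g_j,g_1\cdots g_{j-1})\le Z$, each value again comes from $\lessapprox1$ paths. There are at most $ZL|\Omega|/h$ active lines, and the bound follows.

In case (B), choose $j\ge3$ with $G^{j-1/4}\le U_0<G^{j+3/4}$. An endpoint allows $O(1+G^{2j}/V_0)$ values of $w$. Once the moduli are known, it allows $O(Z^j(1+G^j/U_0))$ choices for the changes of the spatial labels. Since $|\Omega|\ll U_0$,
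\[
(Lh/Z^2)^j\lesssim Z^{5j}U_0(1+G^j/U_0)^3\ll Z^{5j}G^{j+3/4}.
\]
Taking $j$th roots completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{low}}

For each $G=G_0Z^{-l}\ge Z$, apply Lemma \ref{peel} to the set of slices at scale $V$, and to the spatial coordinates of each slice at scale $U$. Let $n_z$ be the product of all integers attached to $z$ or to its slice. Put $S(G)=\sum_{g\le G}S_g/g$. Trivially $S(G)\lessapprox|Y|$ for $G\le Z$. It therefore suffices to show, for each of our $O(1)$ values of $G$, that
\begin{equation}\label{rec}
S(G)\lesssim S(G/Z)+Z^CK|Y|.
\end{equation}
By the triangle inequality, we may restrict the terms $G/Z<g\le G$ to one temporal incidence set, and to spatial incidence sets that are all degenerate or all of one type.

If the spatial sets are degenerate, \eqref{deg} bounds the restricted $\rho_g$ by $\lesssim\sum_d\rho_d$, where $d\mid g$ and $d<G/Z$. For each $d$, apply \eqref{all} at scale $V/d$ with weights $\rho_d(\sigma)^{1/2}$. This is allowed since there are at most $N$ slices. The contribution is $\lesssim S(G/Z)$.

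If the temporal set is degenerate, \eqref{deg} and Minkowski's inequality bound the contribution by
\[
\lesssim\sum_{d<G/Z}\frac1d\sum_{d\text{-classes }D}\Big(\sum_{\sigma\subset D}\Big(\sum_{f\le G/d}\frac{\rho_{df}(\sigma)}f\Big)^{1/2}\Big)^2.
\]
By Lemma \ref{bessel}(a), a slice has at most $K^4\le U/G$ points. So \eqref{all} bounds the innermost sum by $\lesssim\rho_d(\sigma)$, and we again get $S(G/Z)$.

Finally, let the temporal and spatial types be $(L_1,h)$ and $(L_2,k)$, and put $L=\min(L_1,L_2)$. Cauchy--Schwarz in each class bounds the contribution by $ZLhk|Y|/G$. By \eqref{all} in space it is also $\lesssim h|Y|$, and by \eqref{all} in time it is $\lesssim k|Y|$. We may thus assume $h,k\ge K$, and we must prove
\begin{equation}\label{goal}
Lhk\lessapprox KG.
\end{equation}

Write $G=K^\gamma$, so $\gamma\le4$, and let $\mu\le K^4$ be the size of the largest slice. There are $\lesssim K^9/(\varrho\mu)$ slices, and $V\ge K^{18}/\varrho$. Lemma \ref{paths} in time gives
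\begin{equation}\label{time}
L^{j-i}h^j\lessapprox K^9/\mu\qquad\text{if }(2j-i)\gamma\le18.
\end{equation}
Since $U\ge K^5G$, Lemma \ref{paths} in space gives
\[
k^2\lessapprox\mu,\qquad Lk^2\lessapprox\mu(1+G^2/K^5),\qquad k^3\lessapprox\mu(1+G^3/K^5).
\]
Multiply \eqref{time} by one of these bounds, and use $h\ge K$, $L\ge1$ and $k^2\lessapprox K^4$:
\[
\begin{array}{c|c|l|l}
\gamma&(j,i)&\text{product}&\text{bound for }Lhk\\ \hline
{[7/2,4]}&(2,0)&L^2h^2k^2\lessapprox K^9&K^{9/2}\\
{[3,7/2]}&(3,1)&L^2h^3k^2\lessapprox K^9&K^4\\
{[5/2,3]}&(4,2)&L^2h^4k^2\lessapprox K^9&K^{7/2}\\
{[9/4,5/2]}&(4,1)&L^4h^4k^2\lessapprox K^9&K^{13/4}\\
{[4/3,9/4]}&(5,2)&L^3h^5k^3\lessapprox K^9+K^4G^3&K^{7/3}+K^{2/3}G\\
{(0,4/3]}&(6,2)&L^4h^6k^3\lessapprox K^9&K^2
\end{array}
\]
In the last row, note that $K\le k\ll ZG$, since an active line has more than $k/Z$ points. So \eqref{goal} holds in every case, which proves \eqref{rec}. \qed

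\section{Proof of Proposition \ref{top}}

\subsection{Boxes of small modulus}

\begin{lemma}\label{quarter}
If $G\le K^3/\varrho$, then $\sum_{g\le G}g^{-1}\sum_{g\text{-boxes }W}|W|^2\lessapprox G^{1/4}|Y|$.
\end{lemma}

\begin{proof}
Let $A(G)$ be the least constant such that
\[
\sum_{g\le G'}\frac1g\sum_{bg\text{-boxes }W}|W\cap Y'|^2\le A(G)|Y'|
\]
whenever $G'\le G$, $bG'\le K^3/\varrho$, and $Y'\subset Y$ has at most one point in each spatial $b$-cell. Clearly $A(G)\ll G$. It suffices to prove $A(G)\lesssim A(G/Z)+Z^CG^{1/4}$, and in doing so we may take $G'=G\ge Z$.

After multiplication by $b$, the set $Y'$ is of kind (B) at scales $(U/b,V/b)$. Apply Lemma \ref{peel}. By Lemma \ref{paths}, a set of type $(L,h)$ contributes at most $ZLh|Y'|/G\lessapprox G^{1/4}|Y'|$. For a degenerate set, use \eqref{deg} to split each box into $bd$-classes, and apply \eqref{all} in space within each class. Lemma \ref{bessel}(a) permits this, and the contribution is $\lesssim A(G/Z)|Y'|$.

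The remaining incidences have $c=\gcd(g,n_\omega)>Z$. Split each box according to $c$, and let $Y'_c=\{\omega\in Y':c\mid n_\omega\}$. This set is a union of $O(c)$ sets with at most one point in each spatial $bc$-cell. Writing $g=cg'$ and using Cauchy--Schwarz, we bound the contribution by $\lesssim\sum_{Z<c\le G}A(G/c)|Y'_c|\lesssim A(G/Z)|Y'|$.
\end{proof}

Let $N_f(z)$ be the size of the $f$-box of $z$, and put $\Gamma_g(z)=\max_{f\mid g}N_f(z)/\sqrt f\ge1$.

\begin{lemma}\label{base}
For $g\sim G$ with $g\le K^3/\varrho$, let $Y^g\subset Y$ be a set on which $\Gamma_g\ge\Gamma$, and which meets each $g$-box in no points or in at least $n_0$ points. Then $\delta=\sum_g|Y^g|/(G|Y|)$ satisfies
\[
\delta n_0\lessapprox K,\qquad\delta^2n_0\Gamma\lessapprox1.
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{quarter}. For the second, attach three parameters to $z\in Y^g$: a divisor $f$ attaining $\Gamma_g(z)$, the dyadic size $n_1$ of $N_f(z)$, and the dyadic number $\mu$ of $f$-boxes of that size in the $f$-class of $z$. Keep the most popular triple in each $g$-box. At a cost $\lesssim1$ we may fix $n_1$, $\mu$ and a range $f\sim H$, so that $n_1\gg\Gamma\sqrt H$. Let $\mathcal B_f$ be the family of all $f$-boxes with parameters $n_1,\mu$. Lemma \ref{quarter} gives $\sum_fn_1^2|\mathcal B_f|/f\lessapprox H^{1/4}|Y|$.

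Each retained $g$-box meets $\gtrsim\lambda:=n_0/n_1$ members of its family $\mathcal B_f$. For fixed $f$, we claim that the total number of such meetings is $\lesssim(G/f)|\mathcal B_f|\lambda^{-1/2}$. This is trivial if $\lambda\le1$. Otherwise, either the members in a box come from at least $\sqrt\lambda$ different $f$-classes, or half of them come from $f$-classes that each supply $\gtrsim\sqrt\lambda$ members. Apply \eqref{all} in time in the first case, recalling that each class has $\sim\mu$ members. Apply it in space, within each class, in the second. This proves the claim, and hence
\[
\sum_g|Y^g|\lesssim G\lambda^{-1/2}\sum_f\frac{n_1|\mathcal B_f|}f\lessapprox\frac{G|Y|H^{1/4}}{\sqrt{n_0n_1}}\ll\frac{G|Y|}{\sqrt{n_0\Gamma}}.\qedhere
\]
\end{proof}

\subsection{A sum--product type estimate}

\begin{lemma}\label{SP}
Let $1\le R<P/2$, and take cells at scale $PR$. Let $X\subset\T$ consist of $\mu$ points with mutual distances greater than $2/(PR)$. For each of $L$ primes $p\in\cP$, select some $p$-cells, each containing $\sim k$ points of $X$, where $k\ge2$. Then the number $\mathcal I$ of incidences between $X$ and the selected cells satisfies
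\[
\mathcal I\lessapprox\frac{\mu^2}k\Big(1+\frac LR+\sqrt{\frac{LP}{Rk}}\Big).
\]
\end{lemma}

\begin{proof}
Assume $\mathcal Ik\ge C\mu^2$ with $C$ large. There are $\asymp\mathcal Ik$ triples $(x,x',p)$ with $x\ne x'$ in one selected $p$-cell. By Cauchy--Schwarz, there are $\gg\mathcal I^2k^2/\mu^2$ quadruples $(x,x',p,p_1)$ with this property for two different primes. There are $\asymp\mathcal I/k$ selected cells, so the intersection $X_1$ of $X$ with some selected $p_1$-cell satisfies
\begin{equation}\label{sp1}
\sum_{p\ne p_1}\vartheta_p^*(R)\gg\mathcal Ik/\mu^2.
\end{equation}
Here the sum is over our $L$ primes, $\vartheta_p(H)$ is the proportion of pairs in $X_1^2$ with $\|p(x-x')\|\le1/H$, and $\vartheta_p^*(H)=\vartheta_p(H)-1/|X_1|$.

Let $Q(m)=\big||X_1|^{-1}\sum_{x\in X_1}e(mx)\big|^2$. All differences $y$ of $X_1$ have $\|p_1y\|\le1/R$. Comparison with Fej\'er kernels therefore gives, for $1\le H\le R$,
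\[
A_p(H):=\frac1R\sum_{|r|\le H}\sum_{|r_1|\le R}Q(rp+r_1p_1)\asymp H\vartheta_p(H).
\]
Choose the largest $H=RZ^{-l}$, $l\ge0$, for which $H<Z$ or $A_p(H/Z)\le A_p(H)/2$. Then $A_p(H)\gg A_p(R)$. If $H<Z$, this gives $\vartheta_p(R)\ll Z/R$. Otherwise we have $H\vartheta_p^*(H)\gg R\vartheta_p^*(R)$. Indeed, this is trivial for $H=R$, and for $H<R$ the diagonal is negligible because $\vartheta_p(H)\gg Z/k$. Thus
\begin{equation}\label{sp2}
R^2\vartheta_p^*(R)^2\ll\frac HR\,\vartheta_p^*(H)\sum_{H/Z<|r|\le H}\ \sum_{|r_1|\le R}Q(rp+r_1p_1).
\end{equation}

Fix $m$ and a nonzero difference $y\in(0,1)$ of $X_1$. We count the triples $(p,r,r_1)$ in \eqref{sp2} with $rp+r_1p_1=m$ and $\|py\|\le1/H$. Let $b,b_1$ be the integers nearest to $py,p_1y$. Then $n=rb+r_1b_1=my+O(1)$ takes $O(1)$ values, and
\[
mb_1-np_1=r(pb_1-p_1b).
\]
This integer is nonzero, since otherwise $p_1\mid b_1$ and $\|y\|\le2/(PR)$. So there are $\lesssim1$ choices of $r$. Given $r$, the congruence $r_1p_1\equiv m\pmod r$ leaves $O(ZR/H)$ choices of $r_1$, and then $p$ is determined.

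By \eqref{LS}, $\sum_{|m|\le2PR}Q(m)\ll PR/k$. Summing \eqref{sp2} over the primes with a given $H\ge Z$, we obtain $\sum\vartheta_p^*(R)^2\lessapprox P/(Rk)$. The lemma follows from \eqref{sp1} and Cauchy--Schwarz.
\end{proof}

\subsection{Proof of Proposition \ref{top}}

We divide the proof into five steps.

\medskip
{\bf Step 1. The sum over $r$.}
Fix $p,z,z'$ with a nonzero term in $\mathrm{II}$, and put $\tau=\theta-\theta'$. Any two integer pairs $(r,j)$ with $|r|\le G_0$ and $|r\tau-j/p|\le1/(NP)$ have determinant less than $1$ in absolute value. So they are multiples of one primitive pair $(g_0,j_0)$, with $g_0>0$ and $p\nmid j_0$. The support of $w_z$ forces
\[
\tau=j_0/(pg_0)+O(Z/V).
\]
Every nonzero multiple in our range has $p\nmid j$. By \eqref{mob} and \eqref{dom}, the term is
\[
\lessapprox\sum_gR\big(1+R\|pg(\xi-\xi')\|\big)^{-2},\qquad R=G_0/g.
\]
Here $g\le G_0$ runs over the numbers $\operatorname{lcm}(g_0,d,d')$ with $d\mid n_z$ and $d'\mid n_{z'}$. Call these quadruples $(z,z',p,g)$ \emph{admissible}. Counting primitive lattice points shows that
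\begin{equation}\label{few}
\text{each $\tau$ is within $O(Z/V)$ of $O(Z)$ fractions with denominator at most $U$.}
\end{equation}
So each pair $(z,z')$ belongs to $\lessapprox1$ admissible quadruples. The terms with $R\le K$ contribute $\lessapprox K|Y|^2\ll KU|Y|$, and we may assume $g\le K^3/\varrho$.

\medskip
{\bf Step 2. Removing evenly distributed points.}
Fix $g$, and split each $g$-class according to $\gcd(g,n_z)$. In each part, choose a residue class of time labels modulo some $c\mid g$ that maximizes $c^\eta$ times its number of points. Remove these points as a \emph{block}, and repeat. A block contains $\gg1/Z$ of the points remaining when it is chosen, so each class has $\lessapprox1$ blocks. For $c\mid c'\mid g$, a residue class modulo $c'$ contains at most a proportion $(c/c')^\eta$ of the block.

We claim that for each $z$,
\begin{equation}\label{blocks}
\sum_{(p,g,D)}|D|\lessapprox|Y|,
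\end{equation}
where $D$ runs over the blocks containing some $z'$ with $(z,z',p,g)$ admissible.

To see this, let $z''\in D$ have label $j''$. Then $\theta-\theta''$ is within $O(Z/V)$ of a fraction with reduced denominator $pg/\kappa(z'')$. Here $\kappa(z'')=\gcd(j''-j^*,g)$ for a fixed $j^*$, and $\kappa(z')=g/g_0$. The points with a given $\kappa$ lie in one residue class modulo $\operatorname{lcm}(\kappa,c)$. So at least half of $D$ satisfies $l:=\kappa/\gcd(\kappa,c)\le Z$. Since $\gcd(\kappa(z''),c)$ divides $\kappa(z')$, we get $g_0\mid lg/\kappa(z'')$. Also $d'\mid n_{z''}$, by the first splitting. In view of \eqref{few}, such a pair $(z,z'')$ determines $(p,g)$ up to $\lessapprox1$ choices. This proves \eqref{blocks}.

Split each block by the dyadic size $\Gamma$ of $\Gamma_g$, and then by the dyadic number $n_0$ of its points in a $g$-box. Split again into $O(1)$ parts, so that any two occupied spatial $g$-cells are at least $10$ cells apart. Call the resulting sets \emph{rows}, and call their nonempty intersections with $g$-boxes \emph{sites}.

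A point is \emph{poor} for $(p,g)$ if its row has at most $K|D|/R$ points in its spatial $pg$-cell, where $D$ is its block. By \eqref{blocks} and symmetry, the admissible quadruples with a poor point contribute $\lessapprox K|Y|^2\ll KU|Y|$.

\medskip
{\bf Step 3. Counting the remaining points.}
Distribute the rows among $\lessapprox1$ sets. We arrange that, in each set, the rows lie in $g$-classes at least $10$ cells apart and share the parameters $\Gamma$, $n_0$ and the dyadic number $\mu$ of sites. By Cauchy--Schwarz it suffices to treat one range $g\sim G$ and one such set $Y^g$ for each $g$. For these we must bound $\sum_{p,g}R\sum_W|W|^2$, where $W$ runs over the intersections of $pg$-boxes with the points of $Y^g\cap Y_p$ that are not poor.

We pigeonhole three more times. First, keep the points whose row has $\sim k$ sites in their spatial $pg$-cell. Since they are not poor,
\begin{equation}\label{J}
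J:=\mu/k\ll R/K.
\end{equation}
Next, keep the $pg$-classes in which $\sim h$ rows contain such points. Finally, keep the sets $W$ with $|W|\sim n$, and call their family $\mathcal W$. Then $n\ll n_0hk$. Since $PGR\asymp U$, we have to show that
\[
\cC:=\frac{n^2|\mathcal W|}{PG|Y|}\lessapprox K.
\]

Let $\delta\ll1$ be as in Lemma \ref{base}. Let $\pi$ be the number of triples $(p,g,\text{site})$ containing a retained point, divided by $P$ times the total number of sites of all $Y^g$. Then $\cC\ll\delta\pi n$. By \eqref{all} in time, a row is retained for $\lesssim P/h$ primes on average, so $\pi\lesssim1/h$. By \eqref{rich} and \eqref{J}, $\pi\lesssim1/k$. If $h=1$ or $k=1$, these bounds give $\cC\lesssim\delta n_0\lessapprox K$. So assume $h,k\ge2$.

Apply Lemma \ref{SP} to each row, representing its sites by the midpoints of their arcs, and sum by Cauchy--Schwarz. This gives $\pi\lessapprox J/P+J/(Rh)+J/\sqrt{Rhk}$. Taking the geometric mean of the middle term and $1/k$, we obtain
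\begin{equation}\label{pi}
\pi\lessapprox\frac JP+\frac J{\sqrt{Rhk}}.
\end{equation}

We now use \eqref{G1}. Suppose that $f\mid g$ and that $z_1,z_2\in Y_p$ satisfy $f(\theta_1-\theta_2)=j/p+O(f/V)$ with $p\nmid j$. Then
\begin{equation}\label{sparse}
\#\{z\in E:\|p\nu fr(t-t_1)\|\ll1/N\}\le2ZK^4\qquad\text{for }0<|r|\le U/(pf).
\end{equation}
Indeed, take $t_1^*,t_2^*$ from \eqref{star}. The numbers $\nu fr(t-t_1^*)$ and $\nu fr(t-t_2^*)$ lie within $O(1/(NP))$ of multiples of $1/p$, and these multiples differ by $rj/p\notin\Z$. So $t$ is $p$-linked to $t_1^*$ or to $t_2^*$.

Since $h\ge2$, every retained $pg$-class contains such a pair with $f=g$. The class has $\gg a:=n_0h\mu$ points, so \eqref{sparse} and (Y3) give
\[
nJ\ll a\lessapprox K^4/\varrho.
\]
If the first term of \eqref{pi} dominates, then $\cC\lessapprox a/P\lessapprox1$. Otherwise Lemma \ref{base} yields
\[
\cC^2\lessapprox\frac{\delta^2n^2J^2}{Rhk}\ll\frac{\delta^2n_0\,nJ^2}R\lessapprox\frac{nJ^2}{\Gamma R}.
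\]
We may assume $\cC\ge K$. Using \eqref{J}, we conclude that
\begin{equation}\label{key}
nR\gtrapprox\Gamma K^4,\qquad a\gtrapprox\Gamma K^3,\qquad\varrho\Gamma\lessapprox K.
\end{equation}

\medskip
{\bf Step 4. Almost orthogonality.}
We show that $\Gamma(W)\lesssim\Gamma$ for $W\in\mathcal W$, in the notation of Lemma \ref{bessel} with modulus $pg$. The pairs whose denominator $f$ divides $g$ contribute $\lesssim\Gamma$, because every $f$-box meeting $W$ has $O(\Gamma\sqrt f)$ points.

The other denominators are $q=pf$ with $f\mid g$. For $z\in W$, such a $q$, and a spatial $q$-cell, let $W'$ be the set of $z'\in W$ in that cell with $f(z,z')=q$. Make the choices that maximize $\Gamma'=|W'|/\sqrt q$. Then $\Gamma(W)\lesssim\Gamma+\Gamma'$.

Suppose that $\Gamma'>\Gamma$, so that $\Gamma(W')\le\Gamma(W)\lesssim\Gamma'$. Let $t^*$ be the time given by \eqref{star} for $z$. Lemma \ref{bessel}(b) provides a $q$-cell $I$ with $\mathfrak m_{t^*}(I)\gtrapprox Z^B\sqrt q/K^4$. By \eqref{sparse}, the frequencies $\nu qr$ with $0<|r|\le U/q$ are sparse for $t^*$. So \eqref{one} and \eqref{G2} give
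\[
\mathfrak m_{t^*}(I)\ll\frac qU+Z\sqrt{\frac q{UK}}\lessapprox\sqrt{\frac qU}\lessapprox\frac{\sqrt q}{K^4},
\]
since $U\ge K^9/\varrho\gtrapprox K^8$ by \eqref{key}. This is a contradiction for large $B$.

\medskip
{\bf Step 5. Conclusion.}
Let $z_0$ be any point of $Y$ in a retained $pg$-class. By Step 4 and Lemma \ref{bessel}(b), each $W\in\mathcal W$ in this class lies within $O(Z)$ cells of a $pg$-cell $I$ with
\[
\mathfrak m_{t_0}(I)\gtrapprox\frac{Z^Bn}{\Gamma K^4}.
\]
By the first bound in \eqref{key}, this mass is much larger than $pg/U\asymp1/R$. Each cell $I$ serves $O(Z)$ sets $W$. Therefore \eqref{one} gives
\[
\sum_{0<|r|\le U/(pg)}|F_{p\nu gr}(t_0)|^2\gtrapprox\frac{Rn^2}{\Gamma^2K^8}\,\#\{W\in\mathcal W\text{ in the class}\}.
\]
These frequencies are sparse for $t_0$, by \eqref{sparse}. Sum over the $\gg a$ points $z_0$ of each class, and then over the classes, $p$ and $g$. Each pair $(z_0,m)$ occurs $\lesssim1$ times, so \eqref{energy} yields
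\[
\frac{a\,\cC\,U|Y|}{\Gamma^2K^8}\asymp\frac{aRn^2|\mathcal W|}{\Gamma^2K^8}\lessapprox\frac{N|Y|}{K^5}.
\]
By \eqref{key}, $\cC\lessapprox\varrho\Gamma^2K^3/a\lessapprox\varrho\Gamma\lessapprox K$. \qed

\section{Applications of the maximal estimate}

Both applications follow from \eqref{fractal} and Frostman's lemma, as in \cite{Bar,EL,MYZ}.

\begin{proof}[Proof of Theorem \ref{conv}]
Let $\frac92(\frac12-s)<\beta\le1$, and let $\mu$ satisfy $\mu(I)\le|I|^\beta$ for all arcs. Let $f_j$ be the dyadic frequency pieces of $f$. Apply \eqref{fractal} to the positive and negative frequencies separately. This shows that $\sum_j\sup_t|e^{it\Delta}f_j|$ belongs to $L^{9/2}(\mu)$. Wherever this sum is finite, the series defining $e^{it\Delta}f(x)$ converges uniformly in $t$, so its limit is continuous at $t=0$. By Frostman's lemma, the Borel set where the sum is infinite has dimension at most $\beta$. Finally, $\frac92(\frac12-s)<1$ exactly when $s>\frac5{18}$.
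\end{proof}

\begin{proof}[Proof of Proposition \ref{weyl}]
Write $u_N$ for the sum of length $N$. Completion of sums gives
\[
\max_{N'\le N}|u_{N'}(x,t)|\ll\int_\T|u_N(x+y,t)|\min(N,\|y\|^{-1})\,dy.
\]
Let $\frac92(1-\alpha)<\beta\le1$, and take $\mu$ as above. Apply Minkowski's inequality and \eqref{fractal} to the translates of $\mu$. The set where $\max_{N'\le N}\sup_t|u_{N'}|\ge(N/2)^\alpha$ then has $\mu$-measure $\lesssim N^{\frac92(1-\alpha)-\beta}$. This is summable over dyadic $N$. The Borel--Cantelli lemma and Frostman's lemma finish the proof.
\end{proof}

\end{document}
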